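\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}

\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ln}{\mathcal{L}_n}
\newcommand{\Sop}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\title{Random Latin squares as matrices:\\ invertibility and the circular law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be chosen uniformly at random from all Latin squares with symbols $1,\dots,n$, and regard $L$ as a matrix. We show that $L$ is invertible with probability at least $1-C/\sqrt{\ln n}$, and that the empirical distribution of the eigenvalues of $\sqrt{12}\,n^{-3/2}L$ converges to the uniform measure on the unit disc. The main step is a polynomial lower bound on the smallest singular value of every scalar shift of $L$, obtained by shuffling two rows along their cycles. It rests on an anti-concentration property of row cycles: simultaneously for all vectors $x$ that are not almost constant, most pairs of rows have at least $c\ln n$ cycles whose switching changes $Lx$.
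\end{abstract}

\noindent{\small {\bf AMS 2020 Classification:} 60B20, 05B15, 60C05, 15B52.}

\noindent{\small {\bf Keywords:} circular law, invertibility, Littlewood--Offord theory, random Latin squares, smallest singular value, switching.}

\tableofcontents

\section{Introduction}

A {\it Latin square} of order $n$ is an $n\times n$ array with entries in $[n]=\{1,\dots,n\}$ such that no row and no column contains a repeated entry. We denote the set of these arrays by $\Ln$ and equip it with the uniform probability. A Latin square is also an integer matrix,
$$
 L=\sum_{s=1}^n sP_s,
$$
where the permutation matrix $P_s$ marks the positions of the symbol $s$. The all-ones vector $\one$ is a left and a right eigenvector of $L$ with eigenvalue $n(n+1)/2$, and the other eigenvalues are those of the restriction of $L$ to $\one^\perp$.

Two basic facts about square matrices with i.i.d.\ non-degenerate entries are that they are invertible with high probability, which goes back to Koml\'os \cite{Kom}, and that, under a second moment assumption, their rescaled eigenvalues obey the circular law (see \cite{TV} and the survey \cite{BC}). Much work has gone into extending these facts to matrices whose entries are tied together by constraints. The circular law is known for uniform doubly stochastic matrices \cite{Ng}, for matrices with exchangeable entries \cite{ACW}, and for sums of many independent permutation matrices \cite{BCZ}. For adjacency matrices of random regular digraphs, invertibility was proved by Cook \cite{Cook1} and by Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY1} for growing degrees, and by Huang \cite{Hu} for fixed degrees. The limiting spectral distribution was found in \cite{Cook2,LLTTY2,LLTTY3} for growing degrees, and recently by He and Huang \cite{HH} for fixed degrees.

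A Latin square is a decomposition of the complete digraph (with loops) into $1$-regular digraphs. It satisfies $3n^2$ constraints, where the regular models above satisfy $2n$. This leads to the following question.

\medskip
{\it Is a random Latin square invertible with high probability, and do its eigenvalues obey the circular law?}
\medskip

Neither property holds for every Latin square. The square with rows $1234$, $2143$, $3412$, $4321$ annihilates $(1,-1,-1,1)$, and the tables of abelian groups with random weights have Gaussian limiting spectral distributions \cite{Me}. To the best of our knowledge both parts of the question have been open, and it was not known that even a positive proportion of Latin squares is invertible. The existing results on random Latin squares mostly concern subsquares, transversals and row cycles; see \cite{MW,CGW,KS,KSSS,EMM}.

We answer both parts affirmatively.

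\begin{theoremA}
Let $L$ be uniformly distributed on $\Ln$, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\sqrt{12}\,n^{-3/2}L$. Then $\frac1n\sum_i\delta_{\lambda_i}$ converges weakly, in probability, to the uniform probability measure on the unit disc of $\C$. Moreover, in probability,
$$
 n^{-3/2}\,|\det L|^{1/n}\longrightarrow (12e)^{-1/2}.
$$
\end{theoremA}

The main part of the proof is the following quantitative form of invertibility.

\begin{theoremB}
There is an absolute constant $C$ such that for every $n\ge2$ and every $\zeta\in\C$,
$$
 \p\Big\{\min_{x\perp\one,\ \|x\|=1}\|(L-\zeta I)x\|\le n^{-33}\Big\}\le\frac{C}{\sqrt{\ln n}}.
$$
In particular, $\p\{\det L=0\}\le C/\sqrt{\ln n}$.
\end{theoremB}

We have not optimized the exponent, and we expect the true singularity probability to be much smaller than this bound.

\smallskip

Let us describe the methods. The standard way to study a random Latin square is to compare it with a model built row by row \cite{MW,KS}. The comparison loses a factor $\exp(Cn\ln^2n)$, so it only transfers events of extremely small probability. Singularity is not such an event in the usual independent models. For instance, two independent random permutations coincide with probability $1/n!$.

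We follow instead the scheme of \cite{LLTTY1}, which develops the shuffling method of Cook \cite{Cook1}. It has three steps. One first shows that null vectors are not almost constant. One then re-randomizes two rows while keeping their sum and all other rows fixed, and applies the Littlewood--Offord inequality. Finally one double counts over pairs of rows. Two new difficulties appear for Latin squares.

The first is that two rows cannot be shuffled entry by entry. They can only be exchanged on whole {\it row cycles}. Cavenagh, Greenhill and Wanless \cite{CGW} showed that two given rows typically have more than $(\ln n)^{1-o(1)}$ cycles. However, a cycle is useful only if a certain signed sum of coordinates of the null vector along it is not small, and the null vector depends on the whole square. In Section~\ref{s:cycles} we prove that most pairs of rows have $c\ln n$ useful cycles, with a failure probability small enough for a union bound over all vectors that are not almost constant.

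The second is that almost constant vectors cannot be excluded by sparsity of the matrix or by independence of its rows. We use the symmetry that relabels the symbols. For a fixed vector $u$, the product $Lu$ is a linear function of the labels. The matrix of this function has many singular values that are not too small, and this property fails so rarely that the row-by-row comparison applies. The labels then provide the small ball estimate.

To pass from Theorem~B to Theorem~A we use Girko's Hermitization (see \cite{BC}) and, once more, the randomness of the labels. We derive an approximate matrix Dyson equation, in the manner of \cite{HT}, and prove its stability in the Hilbert--Schmidt norm. The main combinatorial input at this stage is the count of cuboctahedra due to Kwan, Sah, Sawhney and Simkin \cite{KSSS}. An operator close to our $\Sop$ was used in \cite{EMM} to define quasirandom Latin squares.

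Section~\ref{s:cycles} contains the combinatorial results, Section~\ref{s:inv} proves Theorem~B, and Section~\ref{s:circ} proves Theorem~A. The letters $c,C,c_1,\dots$ stand for positive constants, which are absolute except in Section~\ref{s:circ}. We assume throughout that $n$ is sufficiently large.

\section{Row cycles of random Latin squares}\label{s:cycles}

\subsection{Notation and preliminaries}

We write $\|\cdot\|$ for the Euclidean norm and for the operator norm, and $s_1(M)\ge s_2(M)\ge\dots$ for the singular values of a matrix $M$. A vector is {\it $k$-sparse} if it has at most $k$ non-zero coordinates. By the volume argument, every subset of the unit sphere of $\C^k$ contains an $\eps$-net of itself with at most $(3/\eps)^{2k}$ points, for $0<\eps<1$.

Fix
$$
 \gamma=10^{-4},\qquad \kappa=n^{-16}.
$$
A unit vector $x\in\C^n$ is {\it almost constant} if there is $\lambda\in\C$ with
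$$
 |\{j:\ |x_j-\lambda|\ge\kappa\}|\le\gamma n.
$$
Otherwise $x$ is {\it spread}.

We identify the $i$-th row of $L$ with the permutation $R_i:j\mapsto L_{ij}$ from columns to symbols. Two permutations are {\it discordant} if they differ in every column. The {\it cycles} of a pair of permutations $r,R$ are the orbits of $r^{-1}R$. They partition the set of columns, and $r(O)=R(O)$ for every cycle $O$. For $x\in\C^n$ put
$$
 b_x(O)=\sum_{k\in O}x_k\,\big(R(k)-r(k)\big).
$$
Neither the cycles nor the numbers $|b_x(O)|$ depend on the order of $r$ and $R$. If two rows of a Latin square are exchanged on a union of their cycles, the result is a Latin square in which these rows have the same cycles.

We use three classical facts.

\smallskip\noindent
{\bf (F1)} A $k$-regular bipartite graph with parts of size $n$ has at least $n!\,(k/n)^n$ and at most $(k!)^{n/k}$ perfect matchings (the Egorychev--Falikman and Bregman theorems; see \cite{LW}).

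\smallskip\noindent
{\bf (F2)} Let $f$ be a function of two independent uniform permutations of $[n]$ that changes by at most $a$ under a transposition in either one. Then $\p\{f\le\E f-t\}\le\exp(-t^2/(4a^2n))$ for $t>0$. This is Azuma's inequality for the martingale that reveals the values one at a time.

\smallskip\noindent
{\bf (F3)} If $b_1,\dots,b_K$ are real numbers with $|b_i|\ge a$, then an interval of length less than $a$ contains at most $2^K/\sqrt K$ of the $2^K$ subset sums (Erd\H{o}s \cite{Er}).

\subsection{Building a Latin square row by row}

Let $\p^*$ be the law on $\Ln$ under which each row, given the preceding ones, is uniform among the permutations discordant with all of them. If there are $i$ preceding rows, these permutations are the perfect matchings of an $(n-i)$-regular bipartite graph. The next lemma is a form of the comparison from \cite{MW,KS}.

\begin{lemma}\label{l:comp}
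For every $\mathcal E\subset\Ln$ one has $\p(\mathcal E)\le \exp(2n\ln^2n)\,\p^*(\mathcal E)$. Under $\p^*$, the conditional law of a row given $i\le n/2$ preceding rows is at most $e^{2i}$ times the uniform law on permutations.
\end{lemma}

\begin{proof}
Put $k=n-i$. By (F1) and the inequalities $n!\ge(n/e)^n$ and $k!\le ek(k/e)^k$, the number of choices for row $i+1$ lies between $(k/e)^n$ and $(ek)^{n/k}(k/e)^n$. The lower estimates bound $|\Ln|$ from below, and the upper estimates bound $\p^*(L)$ from below. Thus for every $L$,
$$
 \frac{\p(L)}{\p^*(L)}\le\prod_{k=1}^n(ek)^{n/k}\le\exp(2n\ln^2n).
$$
The second assertion follows from (F1), since $(1-i/n)^n\ge e^{-2i}$.
\end{proof}

\begin{lemma}\label{l:switch}
Let $R$ be uniform among the permutations discordant with $i\le n/8$ given permutations. Condition on at most $n/4$ entries of $R$. Then for every remaining column $l$ and every symbol $s$, the probability that $R(l)=s$ is at most $2/n$.
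\end{lemma}

\begin{proof}
The rest of $R$ is a uniform perfect matching in a bipartite graph with parts of size $N\ge3n/4$, in which every vertex has at most $i$ non-neighbors in the other part. Take a matching with $R(l)=s$. For at least $N-1-2i$ columns $l'\ne l$, exchanging $R(l)$ and $R(l')$ gives another perfect matching. The new matching determines $l'$, as the column containing $s$, and hence determines the old matching. So the probability is at most $1/(N-2i)\le2/n$.
\end{proof}

\subsection{An anti-concentration property for row cycles}

The following theorem supplies the randomness for the shuffling.

\begin{theorem}\label{t:cycles}
There is $c_1>0$ such that, with probability at least $1-e^{-n}$, a random Latin square has the following property. For every spread vector $x$, all but at most $\gamma n^2/4$ unordered pairs of rows have at least $c_1\ln n$ cycles $O$ with $|b_x(O)|\ge\kappa/8$.
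\end{theorem}

The idea is to compare one new row with many old rows at once. Suppose that $N$ entries of the new row are still hidden. Then each old row has about $N$ cells whose appearance would close a useful cycle, so the next entry closes such a cycle with probability of order $1/N$ per old row. Summation over $N$ gives the logarithm. The next lemma makes this precise. We first use it, and prove it at the end of the section.

\begin{lemma}\label{l:row}
There is $c_1>0$ with the following property. Let $x$ be spread, and let $\mathcal R$ be a set of $w$ pairwise discordant permutations, where $1\le w\le2n^{3/5}$. Let $R$ be a uniform permutation. Denote by $\Xi$ the number of pairs $(r,O)$ such that $r\in\mathcal R$, $O$ is a cycle of $r,R$, and $|b_x(O)|\ge\kappa/4$. Then
$$
 \p\{\Xi<c_1w\ln n\}\le\exp(-c_1w\ln n).
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:cycles}]
Fix a spread vector $x$. Call a pair of rows {\it light} if it has fewer than $c_1\ln n$ cycles with $|b_x(O)|\ge\kappa/4$. Put $m=\lceil n^{3/5}\rceil$. If there are more than $\gamma n^2/4$ light pairs, then by averaging some $m$ rows contain at least $\gamma m^2/5$ light pairs. By symmetry, at the cost of a factor $n^m$ we may assume that these are the first $m$ rows. At the cost of a factor $2^{m^2}$ we may also prescribe which of their pairs are light.

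Let $w_i$ be the number of prescribed pairs $\{j,i\}$ with $j<i$. By Lemmas~\ref{l:comp} and \ref{l:row}, the conditional $\p^*$-probability that these pairs are light, given the first $i-1$ rows, is at most $\exp(2m-c_1w_i\ln n)$. Hence the probability of more than $\gamma n^2/4$ light pairs is at most
$$
 n^m\,2^{m^2}\exp\big(2n\ln^2n+2m^2-c_1\gamma m^2(\ln n)/5\big)\le\exp(-n^{6/5}).
$$
Take the union bound over an $n^{-19}$-net of the set of spread vectors, which has at most $(3n^{19})^{2n}$ points. It remains to note that $\|x-x'\|\le n^{-19}$ implies $|b_x(O)-b_{x'}(O)|\le n^{3/2}n^{-19}\le\kappa/8$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:row}]
Reveal the entries of $R$ in an independent, uniformly random order of the columns. Let $N$ be an integer with $n^{9/10}\le N\le n/10$, and put $h=\lfloor n/N\rfloor$. Consider the moment when the set $U$ of hidden columns has size $N$.

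For $r\in\mathcal R$, draw an arc from $k$ to $r^{-1}R(k)$ for every $k\notin U$. The resulting digraph on the columns consists of cycles and of $N$ paths, each ending in $U$. If $(k_1,\dots,k_\ell)$ is one of these paths, then the column $k_\ell$ is hidden and the symbol $r(k_1)$ is unused. We call $(k_\ell,r(k_1))$ the {\it closing cell} of the path. If the next revealed entry is $R(k_\ell)=r(k_1)$, the path becomes a cycle $O$ of $r,R$, with $b_x(O)$ equal to
$$
 b(k_1,\dots,k_\ell)=\sum_{t=1}^{\ell}x_{k_t}\big(r(k_{t+1})-r(k_t)\big),\qquad k_{\ell+1}:=k_1.
$$
The path is {\it useful} if $3\le\ell\le h$ and $|b(k_1,\dots,k_\ell)|\ge\kappa/4$. Let $Y_N$ be the number of cells that close a useful path for at least one $r\in\mathcal R$.

\smallskip\noindent
{\bf Step 1: the number of useful paths.} Fix $r$ and $3\le\ell\le h$. Suppose first that $k_1,\dots,k_\ell,k_1',k_2'$ are independent and uniform in $[n]$. Since $\ell\ge3$, the only term of $b$ that involves both $k_1$ and $k_2$ is $x_{k_1}r(k_2)$. Suppressing the other arguments, we get
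$$
 b(k_1,k_2)-b(k_1',k_2)-b(k_1,k_2')+b(k_1',k_2')=(x_{k_1}-x_{k_1'})\big(r(k_2)-r(k_2')\big).
$$
As $x$ is spread, the right side has modulus at least $\kappa$ with probability at least $\gamma(1-1/n)$. The four terms on the left have the same distribution up to sign, so $\p\{|b|\ge\kappa/4\}\ge\gamma/5$.

Now fix a column $k_0$ and let $k_t=(r^{-1}R)^t(k_0)$ for $1\le t\le\ell$. The law of $(k_1,\dots,k_\ell)$ is within $O(h^2/n)=o(1)$ of the uniform law on $[n]^\ell$ in total variation. So, with probability at least $\gamma/6$, the columns $k_0,\dots,k_\ell$ are distinct and $|b(k_1,\dots,k_\ell)|\ge\kappa/4$. Given such an $R$, the probability that $k_0,k_\ell\in U$ and $k_1,\dots,k_{\ell-1}\notin U$ is at least
$$
 \frac{N(N-1)}{n(n-1)}\Big(1-\frac{N}{n-\ell}\Big)^{\ell-1}\ge c\,\frac{N^2}{n^2}.
$$
In that case $(k_1,\dots,k_\ell)$ is a useful path. Distinct pairs $(k_0,\ell)$ give distinct paths, and there are $n(h-2)\ge n^2/(2N)$ such pairs. Thus the expected number of useful paths for $r$ is at least $c_2N$.

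\smallskip\noindent
{\bf Step 2: common closing cells.} Suppose that the cell $(l,s)$ closes useful paths for two distinct $r,r'\in\mathcal R$. Follow $r^{-1}R$ from $r^{-1}(s)$, and follow $r'^{-1}R$ from $r'^{-1}(s)$, for $h$ steps each. This queries at most $2h$ values of $R$. Both paths end at $l$ and have at least one arc, so the symbols $r(l)$ and $r'(l)$ both occur among the answers. These symbols are distinct by discordance. Every new answer is uniform among at least $n-2h$ symbols, so the event has probability at most $16h^2/n^2$.

Summing over the cells and over the pairs $r,r'$, and using $wh^2\le2n^{4/5}=o(N)$, we obtain
$$
 \E Y_N\ge c_2wN-8w^2h^2\ge c_2wN/2.
$$

\smallskip\noindent
{\bf Step 3: concentration.} A transposition in $R$, or in the order of the columns, removes at most two arcs from each digraph and adds at most two. Each removal or addition creates or destroys at most three paths in total. So $Y_N$ changes by at most $12w$, and (F2) gives
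\begin{equation}\label{e:YN}
 \p\{Y_N<c_2wN/4\}\le\exp(-cN^2/n)\le\exp(-cn^{4/5}).
\end{equation}

\smallskip\noindent
{\bf Step 4: summation over $N$.} The number $Y_N$ is determined by the revealed entries, and the next entry is uniform among the $N^2$ available cells. Let $I_N$ be the indicator that it is one of the $Y_N$ closing cells. Then $\Xi\ge\sum_NI_N$. The conditional expectation of $e^{-I_N}$ is at most $\exp(-Y_N/(2N^2))$, and therefore
$$
 \E\exp\Big(-\sum_NI_N+\frac12\sum_N\frac{Y_N}{N^2}\Big)\le1.
$$
If none of the events in \eqref{e:YN} occurs, then $\sum_NY_N/N^2\ge c_3w\ln n$. By Markov's inequality,
$$
 \p\{\Xi<c_3w(\ln n)/8\}\le\exp(-3c_3w(\ln n)/8)+n\exp(-cn^{4/5}).
$$
Since $w\ln n=o(n^{4/5})$, the lemma holds with $c_1=c_3/8$.
\end{proof}

\section{Invertibility of Latin squares}\label{s:inv}

In this section we prove Theorem~B. Since $\|L\|=n(n+1)/2$, the theorem is trivial for $|\zeta|>n^2$. We therefore fix $|\zeta|\le n^2$ and write $A=L-\zeta I$, so that $\|A\|\le2n^2$. The matrix $A$ commutes with the orthogonal projection $\Pi$ onto $\one^\perp$.

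\subsection{Auxiliary results}

We begin with the standard choice of coordinates by maximal volume.

\begin{claim}\label{c:pivot}
For every proper subspace $H\subset\C^n$ there are a set $J\subset[n]$ with $|J|=\dim H$ and coefficients $c_{st}$ such that
$$
 \Big|v_s-\sum_{t\in J}c_{st}v_t\Big|\le\sqrt n\,\dist(v,H)\qquad\text{for all }v\in\C^n,\ s\notin J.
$$
\end{claim}

\begin{proof}
Write a basis of $H$ as the columns of a matrix, and let $J$ index a full-size square submatrix whose determinant has maximal modulus. By Cramer's rule there are $c_{st}$ with $|c_{st}|\le1$ such that the functional $v_s-\sum_{t\in J}c_{st}v_t$ vanishes on $H$. Its norm is at most $\sqrt n$.
\end{proof}

\begin{lemma}\label{l:ball}
Let $M$ be an $n\times n$ matrix with $s_\rho(M)\ge\theta>0$, and let $\sigma$ be a uniform permutation of $[n]$, viewed as a vector. Then for every $a\in\C^n$,
$$
 \p\Big\{\|M\sigma-a\|<\frac{\theta}{2\sqrt n}\Big\}\le\frac1{\rho!}.
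$$
\end{lemma}

\begin{proof}
Let $H$ be the span of the last $n-\rho$ right singular vectors of $M$, and take $J$ from Claim~\ref{c:pivot}. If $\sigma$ and $\sigma'$ both satisfy the inequality, then $\dist(\sigma-\sigma',H)<1/\sqrt n$. If they also agree on $J$, then all coordinates of the integer vector $\sigma-\sigma'$ have modulus less than $1$, so $\sigma=\sigma'$. Hence at most $n!/\rho!$ permutations satisfy the inequality.
\end{proof}

\subsection{Almost constant vectors}

We show that almost constant vectors in $\one^\perp$ are not close to the kernel of $A$.

\begin{theorem}\label{t:AC}
With probability at least $1-e^{-\sqrt n}$, every almost constant unit vector $x\perp\one$ satisfies $\|Ax\|>n^{-15}$.
\end{theorem}

Realize the random Latin square as $L_{ij}=\sigma(L'_{ij})$, where $L'$ is uniform on $\Ln$ and $\sigma$ is an independent uniform permutation. For $u\in\C^n$ define the $n\times n$ matrix $M_u=M_u(L')$ by
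$$
 M_u(i,s)=u_j,\qquad\text{where $j$ is the column with }L'_{ij}=s.
$$
Every row and every column of $M_u$ is a rearrangement of $u$, and $Lu=M_u\sigma$. Since $A\one$ does not depend on $L$,
\begin{equation}\label{e:linear}
 A\Pi u=M_u\sigma-a(u)
\end{equation}
for a non-random vector $a(u)$. To apply Lemma~\ref{l:ball} we need lower bounds on singular values of $M_u$. For very sparse $u$ they are deterministic. For the other sparse vectors they are given by the next lemma. Put
$$
 k=\lceil n^{1/4}\rceil,\qquad \tau=n^{-5},\qquad \rho=\lfloor n/100\rfloor.
$$

\begin{lemma}\label{l:rank}
Let $u$ be a $\gamma n$-sparse unit vector with at least $k$ coordinates of modulus at least $\tau$. Then
$$
 \p\{s_\rho(M_u)<n^{-23/2}/16\}\le\exp(-n^{6/5}).
$$
\end{lemma}

\begin{proof}
We work under $\p^*$ and expose the first $4\rho$ rows of $L'$. Let $U$ be a set of $k$ columns on which $|u_j|\ge\tau$, and put $\theta=\tau/(4\sqrt n)$. Let $R$ be one of these rows of $L'$, and let $v$ be the corresponding row of $M_u$, so that $v_{R(j)}=u_j$. We claim that, given the preceding rows, every subspace $H$ with $\dim H<2\rho$ satisfies
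\begin{equation}\label{e:dist}
 \p^*\{\dist(v,H)<\theta\}\le2^{-k}.
\end{equation}

Take $J$ and $c_{st}$ from Claim~\ref{c:pivot}, and let
$$
 B=\Big\{s\notin J:\ \Big|\sum_{t\in J}c_{st}v_t\Big|\ge\tau/2\Big\}.
$$
This set is determined by the restriction of $R^{-1}$ to $J$. If $\dist(v,H)<\theta$, then $B$ lies in the support of $v$, so $|B|\le\gamma n$, and moreover $R(U)\subset J\cup B$.

By Lemma~\ref{l:switch}, the probability that $R$ sends at least $k/2$ columns of $U$ into $J$ is at most $2^k(2|J|/n)^{k/2}\le(2/5)^k$. Now condition on a restriction of $R^{-1}$ to $J$ for which this does not happen and $|B|\le\gamma n$. By the same lemma, the remaining columns of $U$ are all sent into $B$ with probability at most $(2\gamma)^{k/2}\le(2/5)^k$. This proves \eqref{e:dist}.

Go through the first $4\rho$ rows of $M_u$, and select a row if its distance from the span of the previously selected rows is at least $\theta$. Stop when $2\rho$ rows have been selected. If this never happens, at least $2\rho$ rows are rejected. By \eqref{e:dist} and Lemma~\ref{l:comp}, that event has $\p$-probability at most
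$$
 \exp(2n\ln^2n)\,2^{4\rho}\,2^{-2\rho k}\le\exp(-n^{6/5}).
$$
Otherwise the selected rows form a matrix whose $2\rho$ singular values have product at least $\theta^{2\rho}$ and are each at most $\sqrt n$. Its $\rho$-th singular value $s$ then satisfies $s^{\rho+1}n^{(\rho-1)/2}\ge\theta^{2\rho}$. Hence $s_\rho(M_u)\ge s\ge\theta^2/\sqrt n=n^{-23/2}/16$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:AC}]
We first show that, with the required probability,
\begin{equation}\label{e:sparse}
 \|A\Pi u\|\ge n^{-13}\qquad\text{for all $\gamma n$-sparse unit vectors }u.
\end{equation}

\smallskip\noindent
{\bf Case 1: $u$ is $k$-sparse.} Choose $j$ with $|u_j|\ge k^{-1/2}\ge n^{-1/2}$. The entries $M_u(i,L'_{ij})$, $i\le n$, all equal $u_j$, and they lie in distinct rows and columns. Join two indices $i\ne i'$ if $M_u(i',L'_{ij})\ne0$ or $M_u(i,L'_{i'j})\ne0$. This graph has degrees at most $2k-2$, so it has an independent set of size $\rho'=\lceil n/(2k)\rceil$. That set gives a $\rho'\times\rho'$ submatrix of $M_u$ equal to $u_j$ times the identity. Therefore $s_{\rho'}(M_u)\ge n^{-1/2}$.

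By \eqref{e:linear} and Lemma~\ref{l:ball}, $\p\{\|A\Pi u\|<1/(2n)\}\le1/\rho'!$. The $k$-sparse unit vectors have an $n^{-5}$-net of size at most $n^k(3n^5)^{2k}$, while $\rho'\ge n^{3/4}/3$. So with probability at least $1-\exp(-n^{2/3})$, all of them satisfy
$$
 \|A\Pi u\|\ge\frac1{2n}-2n^{-3}\ge\frac1{4n}.
$$

\smallskip\noindent
{\bf Case 2: fewer than $k$ coordinates of $u$ have modulus at least $\tau$.} Then $u$ is within $n^{-9/2}$ of a $k$-sparse vector. On the event from Case~1 we get $\|A\Pi u\|\ge1/(8n)$.

\smallskip\noindent
{\bf Case 3: $u$ satisfies the assumptions of Lemma~\ref{l:rank}.} The set of such vectors has an $n^{-16}$-net of size at most $2^n(3n^{16})^{2\gamma n}\le 2^nn^{34\gamma n}$. By \eqref{e:linear} and Lemmas~\ref{l:rank} and \ref{l:ball}, each point of the net satisfies $\|A\Pi u\|\ge n^{-12}/32$, except with probability $\exp(-n^{6/5})+1/\rho!$. We have $\rho!=n^{(1/100-o(1))n}$ and $34\gamma<1/100$. So with probability at least $1-e^{-n}$, all vectors of this case satisfy
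$$
 \|A\Pi u\|\ge n^{-12}/32-2n^{-14}\ge n^{-13}.
$$

\smallskip
This proves \eqref{e:sparse}. Now let $x\perp\one$ be an almost constant unit vector. Write $x-\lambda\one=u+u'$, where $u$ is $\gamma n$-sparse and $\|u'\|\le\kappa\sqrt n$. Then $x=\Pi u+\Pi u'$, and so $\|u\|\ge1/2$. By \eqref{e:sparse},
$$
 \|Ax\|\ge n^{-13}/2-2n^{-27/2}>n^{-15}.\qedhere
$$
\end{proof}

\subsection{Proof of Theorem B}

Put $t=n^{-33}$ and $K=c_1\ln n$. Let $\Omega\subset\Ln$ be the set of squares $L$ that have the property in Theorem~\ref{t:cycles} and for which the conclusion of Theorem~\ref{t:AC} holds for both $L$ and $L^T$. Since $L^T$ is also uniform on $\Ln$, we have $\p(\Omega^c)\le3e^{-\sqrt n}$.

Let $\mathcal E$ be the set of $L\in\Omega$ for which the minimum in Theorem~B is at most $t$. The restrictions of $A$ and $A^T$ to $\one^\perp$ have the same singular values. So for each $L\in\mathcal E$ we can fix unit vectors $x=x(L)$ and $y=y(L)$ in $\one^\perp$ with
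$$
 \|Ax\|\le t,\qquad\|A^Ty\|\le t.
$$
Both vectors are spread, by the definition of $\Omega$.

For $i<j$, let $\mathcal E_{ij}$ be the set of $L\in\mathcal E$ such that $|y_i-y_j|\ge\kappa$ and the rows $i,j$ have at least $K$ cycles with $|b_x(O)|\ge\kappa/8$. The next lemma is the shuffling step.

\begin{lemma}\label{l:shuffle}
For all $i<j$ one has $\p(\mathcal E_{ij})\le\sqrt{2/K}$.
\end{lemma}

\begin{proof}
Call two Latin squares equivalent if one is obtained from the other by exchanging rows $i$ and $j$ on a union of their cycles. It suffices to bound the proportion of $\mathcal E_{ij}$ in each equivalence class that meets it.

Fix $L_0\in\mathcal E_{ij}$ and put $x=x(L_0)$. The members $L$ of its class correspond bijectively to the sets $\mathcal O$ of cycles of $r=R_i(L_0)$ and $R=R_j(L_0)$. With $e_1,\dots,e_n$ the standard basis,
$$
 (L-L_0)x=\beta\,(e_i-e_j),\qquad\beta=\sum_{O\in\mathcal O}b_x(O).
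$$
Suppose that $L$ also belongs to $\mathcal E_{ij}$, and put $y=y(L)$. Then
$$
 \kappa|\beta|\le|y^T(L-L_0)x|\le|y^T(L-\zeta I)x|+|y^T(L_0-\zeta I)x|\le2t,
$$
so $|\beta|\le\kappa/32$.

At least $K$ of the numbers $b_x(O)$ have modulus at least $\kappa/8$. After multiplying all of them by $\ii$ if necessary, we may assume that at least $K/2$ have real part of modulus at least $\kappa/(8\sqrt2)$. Fix the choices for the other cycles. The real part of $\beta$ must lie in an interval of length $\kappa/16$. By (F3), this happens for a proportion at most $\sqrt{2/K}$ of the remaining choices.
\end{proof}

Let $L\in\mathcal E$. Since $y$ is spread, at least $\gamma n^2/2$ pairs $i<j$ satisfy $|y_i-y_j|\ge\kappa$. Since $x$ is spread, at most $\gamma n^2/4$ pairs fail the condition on cycles. So $L$ belongs to at least $\gamma n^2/4$ of the sets $\mathcal E_{ij}$, and
$$
 \frac{\gamma n^2}{4}\,\p(\mathcal E)\le\sum_{i<j}\p(\mathcal E_{ij})\le\frac{n^2}{2}\sqrt{\frac2K}.
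$$
Together with the bound on $\p(\Omega^c)$, this proves the first assertion of Theorem~B. The second follows by taking $\zeta=0$, because $L\one\ne0$. \qed

\section{The circular law}\label{s:circ}

In this section we fix $z\in\C$ and $T\ge1$. Constants may depend on both.

\subsection{Notation}

For a square matrix $M$ we denote by $\Tr M$ its trace and by $\tr M$ its trace divided by its size. We put $\|M\|_2=(\tr M^*M)^{1/2}$ and $\re M=(M+M^*)/2$.

As before, let $L_{ij}=\sigma(L'_{ij})$. From now on $P_s$ denotes the permutation matrix of the symbol $s$ in $L'$. Put
$$
 X=\frac{\sqrt{12}}{n^{3/2}}\Big(L-\frac{n+1}2\one\one^T\Big)=\frac1{\sqrt n}\sum_s\xi_sP_s,\qquad \xi_s=\frac{\sqrt{12}}n\Big(\sigma(s)-\frac{n+1}2\Big).
$$
Then $X\one=X^T\one=0$ and $\|X\|_2\le1$, and $X$ coincides with $\sqrt{12}\,n^{-3/2}L$ on $\one^\perp$. Define the $2n\times2n$ matrices
$$
 W_s=\begin{pmatrix}0&P_s\\P_s^T&0\end{pmatrix},\qquad Z=-\begin{pmatrix}0&zI\\ \bar zI&0\end{pmatrix},
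$$
and the linear map
$$
 \Sop(M)=\frac1n\sum_sW_sMW_s.
$$
The $W_s$ are symmetric orthogonal matrices with $\tr W_sW_t=\delta_{st}$. Hence $\Sop$ is a self-adjoint contraction for $\|\cdot\|_2$, and it preserves the identity, the trace and positivity.

For $\eta>0$ and real $g=(g_1,\dots,g_n)$, let
$$
 G(g)=\Big(\eta+\ii Z+\frac{\ii}{\sqrt n}\sum_sg_sW_s\Big)^{-1}.
$$
Then $\|G(g)\|\le1/\eta$ and $\re G(g)\ge0$. Moreover,
$$
 h_n(\eta):=\tr G(\xi)=\frac1n\sum_{i=1}^n\frac{\eta}{\eta^2+s_i(X-zI)^2}.
$$
Finally, let $v=v(\eta)$ be the positive solution of
\begin{equation}\label{e:v}
 (\eta+v)^2+|z|^2=1+\eta/v.
\end{equation}
The left side increases in $v$ and the right side decreases, so the solution is unique and smooth in $\eta$. Since $v(\eta+v)\le1$, we have $v\le\min(1,1/\eta)$.

\subsection{Singular values of shifted matrices}

Let $Q(L')$ be the number of tuples $(i_1,i_2,j_1,j_2,i_1',i_2',j_1',j_2')$, with repetitions allowed, such that $L'_{i_aj_b}=L'_{i'_aj'_b}$ for all $a,b\in\{1,2\}$. These tuples are called {\it cuboctahedra}. Kwan, Sah, Sawhney and Simkin \cite{KSSS} proved that, for an absolute constant $C_0$,
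\begin{equation}\label{e:cub}
 \p\{Q(L')\le C_0n^4\}\longrightarrow1.
\end{equation}

\begin{lemma}\label{l:S}
With probability tending to one, $L'$ satisfies
\begin{equation}\label{e:good}
 \Tr\Sop^4\le4C_0\qquad\text{and}\qquad\|\Sop(Z)\|_2\le|z|\,n^{-1/4},
\end{equation}
where the trace is that of an operator on the space of $2n\times 2n$ matrices.
\end{lemma}

\begin{proof}
The number $\Tr(P_aP_b^TP_cP_d^T)$ counts the possibly degenerate $2\times2$ subarrays whose entries, read cyclically, are $a,b,c,d$. The sum of the squares of these numbers is $Q(L')$. Since
$$
 \Tr(W_aW_bW_cW_d)=\Tr(P_aP_b^TP_cP_d^T)+\Tr(P_bP_c^TP_dP_a^T),
$$
we obtain
$$
 \Tr\Sop^4=n^{-4}\sum_{a,b,c,d}\big(\Tr W_aW_bW_cW_d\big)^2\le4Q(L')/n^4.
$$
Now \eqref{e:cub} gives the first bound.

Next, direct multiplication gives
$$
 \|\Sop(Z)\|_2^2=|z|^2\,\Big\|\frac1n\sum_sP_s^2\Big\|_2^2=\frac{|z|^2}{n^3}\sum_{s,t}\Tr(P_s^2P_t^{-2}).
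$$
The law of $L'$ does not change if every $P_s$ is replaced by $\Sigma P_s$, where $\Sigma$ is an independent uniform permutation matrix. The term with indices $s,t$ then becomes $\Tr(P_t^{-1}P_s\,\Sigma P_sP_t^{-1}\Sigma^{-1})$. For $s=t$ it equals $n$. For $s\ne t$, both $P_t^{-1}P_s$ and $P_sP_t^{-1}$ have zero diagonal, so its average over $\Sigma$ is $n/(n-1)$. Thus $\E\|\Sop(Z)\|_2^2=2|z|^2/n$, and Markov's inequality gives the second bound.
\end{proof}

\begin{prop}\label{p:local}
Fix $L'$ satisfying \eqref{e:good}. Then for $n^{-1/100}\le\eta\le T$,
$$
 \E_\sigma|h_n(\eta)-v(\eta)|\le n^{-1/20}.
$$
\end{prop}

\begin{proof}
All expectations in this proof are taken with $L'$ fixed.

\smallskip\noindent
{\bf Step 1: independent labels.} Let $g_1,\dots,g_n$ be independent and uniform on $[-\sqrt3,\sqrt3]$, and let $\sigma(s)$ be the rank of $g_s$ among them. Given $g_s$, the variable $\sigma(s)-1$ is binomial with parameters $n-1$ and $1/2+g_s/\sqrt{12}$. Hence $\E(\xi_s-g_s)^2\le C/n$. Write $G=G(g)$ and $\bar G=\E G$. By the resolvent identity and the orthonormality of the $W_s$,
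\begin{equation}\label{e:couple}
 \E|h_n(\eta)-\tr G|\le Cn^{-1/2}\eta^{-2}.
\end{equation}

\smallskip\noindent
{\bf Step 2: concentration.} We have $\partial_sG=-\ii n^{-1/2}GW_sG$. The Poincar\'e inequality for the cube gives
$$
 \E\|\Sop(G-\bar G)\|_2^2\le\frac Cn\,\E\sum_s\|\Sop(GW_sG)\|_2^2.
$$
Let $\mathcal T$ be the orthogonal projection onto the span of the $W_s$, followed by the map $M\mapsto GMG$. It has rank at most $n$ and norm at most $\eta^{-2}$. The last sum is the squared Hilbert--Schmidt norm of the operator $\Sop\mathcal T$. By H\"older's inequality for Schatten norms, it is at most $(\Tr\Sop^4)^{1/2}n^{1/2}\eta^{-4}$. Therefore
\begin{equation}\label{e:conc}
 \E|\tr G-\tr\bar G|^2\le\E\|\Sop(G-\bar G)\|_2^2\le Cn^{-1/2}\eta^{-4}.
\end{equation}

\smallskip\noindent
{\bf Step 3: an approximate equation.} Since $\E g_s=0$, $\E g_s^2=1$ and $\|\partial_s^2G\|\le2n^{-1}\eta^{-3}$, Taylor's formula gives
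$$
 \|\E g_sG-\E\partial_sG\|\le Cn^{-1}\eta^{-3}.
$$
Take expectations in the identity $(\eta+\ii Z)G+\ii n^{-1/2}\sum_sg_sW_sG=I$. We get
$$
 \big\|(\eta+\ii Z)\bar G+\E[\Sop(G)G]-I\big\|\le Cn^{-1/2}\eta^{-3}.
$$
By \eqref{e:conc}, replacing $\E[\Sop(G)G]$ by $\Sop(\bar G)\bar G$ makes an error of at most $Cn^{-1/4}\eta^{-3}$ in $\|\cdot\|_2$. Define
$$
 \Gamma=\big(\eta+\ii Z+\Sop(\bar G)\big)^{-1},\qquad \eps=n^{-1/4}\eta^{-4}\le1.
$$
Since $\re\Gamma^{-1}\ge\eta$, we have $\|\Gamma\|\le1/\eta$. Consequently
\begin{equation}\label{e:Gamma}
 \|\bar G-\Gamma\|_2\le C\eps.
\end{equation}

\smallskip\noindent
{\bf Step 4: stability.} Let $\Lambda=(\eta+v+\ii Z)^{-1}$. From $Z^2=|z|^2I$ and \eqref{e:v} we get
$$
 \Lambda=vI-\frac{\ii v}{\eta+v}Z,\qquad\|\Lambda\|^2=\frac{v}{\eta+v}\le1,\qquad\tr\Lambda=v.
$$
Put $D=\Gamma-\Lambda$, so that $\|D\|\le2/\eta$. By the resolvent identity,
$$
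 D=-\Gamma\big(\Sop(D)+F\big)\Lambda,\qquad F=\Sop(\bar G-\Gamma)+\Sop(\Lambda)-vI.
$$
By \eqref{e:good} and \eqref{e:Gamma}, $\|F\|_2\le C\eps$.

Let $B=\re\Gamma$ and $V=\eta+\re\bar G$. Then $\re\Gamma^{-1}=\Sop(V)\ge\eta$, and so $B=\Gamma\Sop(V)\Gamma^*$ is positive definite. Using $\|\Lambda\|\le1$, we obtain
\begin{align*}
 \tr D^*B^{-1}D&\le\tr\big(\Sop(D)+F\big)^*\Sop(V)^{-1}\big(\Sop(D)+F\big)\\
 &\le\tr\Sop(D)^*\Sop(V)^{-1}\Sop(D)+C\eta^{-2}\eps.
\end{align*}
For positive definite $V$, the function
$$
 (D,V)\mapsto\tr D^*V^{-1}D=\max_M\big(2\re\tr M^*D-\tr M^*VM\big)
$$
is convex and invariant under simultaneous unitary conjugation. Since $\Sop$ is an average of such conjugations,
$$
 \tr\Sop(D)^*\Sop(V)^{-1}\Sop(D)\le\tr D^*V^{-1}D.
$$
By \eqref{e:Gamma}, $\|V^{-1}-(\eta+B)^{-1}\|_2\le C\eta^{-2}\eps$. Combining these estimates gives
$$
 \tr D^*\big(B^{-1}-(\eta+B)^{-1}\big)D\le C\eta^{-4}\eps.
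$$
On the other hand, $0<B\le1/\eta$ implies $B^{-1}-(\eta+B)^{-1}\ge\eta^3/(1+T^2)$. Hence
$$
 |\tr\Gamma-v|\le\|D\|_2\le C(\eta^{-7}\eps)^{1/2}\le Cn^{-7/100}.
$$
Together with \eqref{e:couple}, \eqref{e:conc} and \eqref{e:Gamma}, this proves the proposition.
\end{proof}

\subsection{Proof of the main theorem}

Number the eigenvalues so that $\lambda_1,\dots,\lambda_{n-1}$ are those of $X$ on $\one^\perp$. Put
$$
 u_n(z)=\frac1n\sum_{i<n}\ln|\lambda_i-z|,\qquad
 u(z)=\begin{cases}(|z|^2-1)/2,&|z|<1,\\ \ln|z|,&|z|\ge1.\end{cases}
$$
The distribution $\Delta u/(2\pi)$ is the uniform probability measure on the unit disc.

\begin{lemma}\label{l:pot}
For every $z\in\C$, $u_n(z)\to u(z)$ in probability.
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_{n-1}$ be the singular values of $X-zI$ on $\one^\perp$, and let $t_n=|z|$ be its remaining singular value. Then $u_n(z)=\frac1n\sum_{i<n}\ln t_i$. Define
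$$
 f_n(\eta)=\frac1{2n}\sum_{i\le n}\ln(\eta^2+t_i^2),\qquad
 f(\eta)=\frac12\ln\big((\eta+v)^2+|z|^2\big)-\frac{v^2}2.
$$
Clearly $f_n'=h_n$, and \eqref{e:v} gives $f'=v(1+v')-vv'=v$. It also follows from \eqref{e:v} that $v^2\to\max(0,1-|z|^2)$ as $\eta\to0$. So $f(\eta)\to u(z)$ as $\eta\to0$.

Put $\eta_0=n^{-1/100}$. By Lemma~\ref{l:S} and Proposition~\ref{p:local}, for every fixed $T$ we have $\int_{\eta_0}^T|h_n-v|\,d\eta\to0$ in probability. Moreover,
$$
 0\le f_n(T)-\ln T\le\frac{(1+|z|)^2}{2T^2},
$$
and $f(T)-\ln T\to0$ as $T\to\infty$. Letting first $n$ and then $T$ tend to infinity, we conclude that $f_n(\eta_0)\to u(z)$ in probability.

Apply Theorem~B with $\zeta=zn^{3/2}/\sqrt{12}$. With probability tending to one, $t_i\ge n^{-35}$ for all $i<n$. For such $t_i$,
$$
 \ln\Big(1+\frac{\eta_0^2}{t_i^2}\Big)\le C\ln n\cdot\frac{\eta_0^2}{\eta_0^2+t_i^2},
$$
as one sees by considering $t_i\ge\eta_0$ and $t_i<\eta_0$ separately. On this event,
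$$
 |f_n(\eta_0)-u_n(z)|\le C\eta_0\ln n\cdot h_n(\eta_0)+\frac{C\ln n}n.
$$
By Lemma~\ref{l:S} and Proposition~\ref{p:local}, $h_n(\eta_0)\le2$ with probability tending to one. So the right side tends to zero in probability.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $\varphi$ be a smooth function supported in a disc $\mathcal D$. By Schur's inequality, $\frac1n\sum_{i<n}|\lambda_i|^2\le\|X\|_2^2\le1$. It follows that $\int_{\mathcal D}u_n^2$ is bounded by a constant depending only on $\mathcal D$. Lemma~\ref{l:pot} and uniform integrability now give $\E\int_{\mathcal D}|u_n-u|\to0$. Hence, in probability,
$$
 \frac1n\sum_{i<n}\varphi(\lambda_i)=\frac1{2\pi}\int u_n\,\Delta\varphi\longrightarrow\frac1{2\pi}\int u\,\Delta\varphi=\frac1\pi\int_{|z|\le1}\varphi,
$$
where the integrals are with respect to area. The single eigenvalue $\lambda_n$ does not affect the limit. Since the limit is a probability measure, weak convergence in probability follows.

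Finally,
$$
 |\det L|=\frac{n(n+1)}2\Big(\frac{n^{3/2}}{\sqrt{12}}\Big)^{n-1}\exp\big(nu_n(0)\big),
$$
and $u_n(0)\to-1/2$ in probability by Lemma~\ref{l:pot}. This gives the second assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACW} R.~Adamczak, D.~Chafa\"{\i} and P.~Wolff, Circular law for random matrices with exchangeable entries, Random Structures Algorithms 48 (2016).

\bibitem{BCZ} A.~Basak, N.~Cook and O.~Zeitouni, Circular law for the sum of random permutation matrices, Electron. J. Probab. 23 (2018).

\bibitem{BC} C.~Bordenave and D.~Chafa\"{\i}, Around the circular law, Probab. Surv. 9 (2012).

\bibitem{CGW} N.~J.~Cavenagh, C.~Greenhill and I.~M.~Wanless, The cycle structure of two rows in a random Latin square, Random Structures Algorithms 33 (2008).

\bibitem{Cook1} N.~A.~Cook, On the singularity of adjacency matrices for random regular digraphs, Probab. Theory Related Fields 167 (2017).

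\bibitem{Cook2} N.~A.~Cook, The circular law for random regular digraphs, Ann. Inst. Henri Poincar\'e Probab. Stat. 55 (2019).

\bibitem{EMM} S.~Eberhard, F.~Manners and R.~Mrazovi\'c, Transversals in quasirandom Latin squares, Proc. Lond. Math. Soc. 127 (2023).

\bibitem{Er} P.~Erd\H{o}s, On a lemma of Littlewood and Offord, Bull. Amer. Math. Soc. 51 (1945).

\bibitem{HT} U.~Haagerup and S.~Thorbj{\o}rnsen, A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group, Ann. of Math. 162 (2005).

\bibitem{HH} Y.~He and J.~Huang, The oriented Kesten--McKay law for random regular digraphs, arXiv:2609.05297.

\bibitem{Hu} J.~Huang, Invertibility of adjacency matrices for random $d$-regular graphs, Duke Math. J. 170 (2021).

\bibitem{Kom} J.~Koml\'os, On the determinant of $(0,1)$ matrices, Studia Sci. Math. Hungar. 2 (1967).

\bibitem{KSSS} M.~Kwan, A.~Sah, M.~Sawhney and M.~Simkin, Substructures in Latin squares, Israel J. Math. 256 (2023).

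\bibitem{KS} M.~Kwan and B.~Sudakov, Intercalates and discrepancy in random Latin squares, Random Structures Algorithms 52 (2018).

\bibitem{LW} J.~H.~van Lint and R.~M.~Wilson, A Course in Combinatorics, 2nd ed., Cambridge University Press, 2001.

\bibitem{LLTTY1} A.~E.~Litvak, A.~Lytova, K.~Tikhomirov, N.~Tomczak-Jaegermann and P.~Youssef, Adjacency matrices of random digraphs: singularity and anti-concentration, J. Math. Anal. Appl. 445 (2017).

\bibitem{LLTTY2} A.~E.~Litvak, A.~Lytova, K.~Tikhomirov, N.~Tomczak-Jaegermann and P.~Youssef, The smallest singular value of a shifted $d$-regular random square matrix, Probab. Theory Related Fields 173 (2019).

\bibitem{LLTTY3} A.~E.~Litvak, A.~Lytova, K.~Tikhomirov, N.~Tomczak-Jaegermann and P.~Youssef, Circular law for sparse random regular digraphs, J. Eur. Math. Soc. 23 (2021).

\bibitem{MW} B.~D.~McKay and I.~M.~Wanless, Most Latin squares have many subsquares, J. Combin. Theory Ser. A 86 (1999).

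\bibitem{Me} M.~W.~Meckes, The spectra of random abelian $G$-circulant matrices, ALEA Lat. Am. J. Probab. Math. Stat. 9 (2012).

\bibitem{Ng} H.~H.~Nguyen, Random doubly stochastic matrices: the circular law, Ann. Probab. 42 (2014).

\bibitem{TV} T.~Tao and V.~Vu, Random matrices: universality of ESDs and the circular law (with an appendix by M.~Krishnapur), Ann. Probab. 38 (2010).

\end{thebibliography}

\end{document}
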